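\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\title[Coarse isomorphisms and bi-Lipschitz homeomorphisms]{Coarse isomorphisms of polycyclic groups and bi-Lipschitz homeomorphisms of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every coarse equivalence between contractible homogeneous Riemannian manifolds of dimension at least five is close to a bi-Lipschitz homeomorphism, and that every coarse isomorphism between their lattices extends to one. For nilpotent Lie groups this holds in all dimensions $n\ge2$. In particular, every bi-Lipschitz map $\IZ^n\to\IR^n$, $n\ge 2$, extends to a bi-Lipschitz homeomorphism of $\IR^n$, which solves a problem of Alestalo, Trotsenko and V\"ais\"al\"a.
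\end{abstract}

\maketitle

\section{Introduction}

The coarse classification of groups and homogeneous spaces ignores all local structure. We show that for a large class of them the local structure can be recovered: a coarse isomorphism is the trace of a bi-Lipschitz homeomorphism. The first subsection below states this for countable groups. The second contains the results on manifolds from which it follows. The proofs are given in Sections~\ref{s3}, \ref{s6}, \ref{s8} and \ref{s9}.

\subsection{Coarse isomorphisms of groups}

Two maps $f,g$ into a metric space are \emph{$c$-close} if $d(f(x),g(x))\le c$ for all $x$, and \emph{close} if this holds for some $c<\infty$. A map $f:X\to Y$ between metric spaces is
\begin{itemize}
\item \emph{coarse} if it sends uniformly bounded families of sets to uniformly bounded families;
\item a \emph{coarse isomorphism} if it is a bijection which is coarse in both directions;
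\item a \emph{coarse equivalence} if it is coarse and has a coarse inverse up to closeness.
\end{itemize}
Finitely generated groups carry word metrics, and Lie groups carry left-invariant Riemannian metrics.

Countable abelian groups were classified up to coarse equivalence in \cite{BHZ} and up to coarse isomorphism in \cite{BCRZ}. For amenable groups the second relation is strictly finer, even among finitely generated groups \cite{Dy}. By a recent preprint of Burago \cite{Bu}, it is strictly finer among the lattices of a single nilpotent Lie group.

Recall that every polycyclic group has a subgroup of finite index which is a lattice in a simply connected solvable Lie group. Our first theorem describes all coarse isomorphisms between such lattices.

\begin{theorem}\label{t1.1}
Let $\Gamma$ and $\Lambda$ be lattices in simply connected solvable Lie groups $G$ and $H$. Assume that $\dim G\ge5$, or that $G,H$ are nilpotent and $\dim G\ge2$. Then a bijection $\Gamma\to\Lambda$ is a coarse isomorphism if and only if it extends to a bi-Lipschitz homeomorphism $G\to H$.
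\end{theorem}

So the groups $\Gamma,\Lambda$ are coarsely isomorphic exactly when the pairs $(G,\Gamma)$ and $(H,\Lambda)$ are bi-Lipschitz homeomorphic.

The abelian case is already a known problem. Alestalo, Trotsenko and V\"ais\"al\"a \cite{ATV}, and later Navas, asked whether bi-Lipschitz maps defined on Euclidean nets extend to the whole space. Dymond and Kalu\v za \cite{DK1}, \cite{DK2} solved the planar case, with a polynomial bound for the constant, and left the higher dimensions open. We obtain all dimensions, with no explicit bound.

\begin{theorem}\label{t1.2}
For any $n\ge2$ and $L\ge1$ there is $K$ such that every $L$-bi-Lipschitz map $\IZ^n\to\IR^n$ extends to a $K$-bi-Lipschitz homeomorphism of $\IR^n$.
\end{theorem}

For $n=1$ both theorems fail, as a transposition of two integers shows.

\subsection{Coarse equivalences of homogeneous spaces}

A subset of a metric space is an \emph{$L$-Delone set} if its points are at mutual distance $\ge1/L$ and every point of the space is within distance $L$ of it. It is a \emph{Delone set} if this holds for some $L$. A Riemannian manifold is
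\begin{itemize}
\item \emph{homogeneous} if its isometry group is transitive;
\item of \emph{bounded geometry} if it is complete and has bounded sectional curvature and positive injectivity radius;
\item \emph{uniformly contractible} if for each $r$ there is $R$ such that every $r$-ball contracts inside the concentric $R$-ball.
\end{itemize}
Contractible homogeneous manifolds have the last two properties. They include all simply connected solvable Lie groups and all symmetric spaces of non-compact type. The following theorem is the main result of the paper.

\begin{theorem}\label{t1.3}
Let $M$ be a contractible homogeneous Riemannian manifold of dimension $\ge5$, and let $M'$ be a uniformly contractible Riemannian manifold of bounded geometry. Then
\begin{enumerate}
\item every coarse equivalence $M\to M'$ is close to a bi-Lipschitz homeomorphism;
\item every coarse isomorphism between Delone sets of $M$ and $M'$ extends to a bi-Lipschitz homeomorphism $M\to M'$.
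\end{enumerate}
\end{theorem}

\begin{corollary}\label{c1.4}
Two contractible homogeneous Riemannian manifolds of dimension $\ge5$ are coarsely equivalent if and only if they are bi-Lipschitz homeomorphic.
\end{corollary}

Thus the gap between coarse and bi-Lipschitz equivalence, which exists for lattices, does not exist for the ambient spaces.

For nilpotent groups no dimension is excluded and the constants are uniform. We call a map $f$ an \emph{$L$-embedding}, where $L\ge1$, if
$$L^{-1}d(x,y)-L\le d(f(x),f(y))\le Ld(x,y)+L\quad\mbox{for all }x,y.$$
Every coarse equivalence between geodesic spaces is an $L$-embedding for some $L$.

\begin{theorem}\label{t1.5}
Let $G,H$ be simply connected nilpotent Lie groups of the same dimension $n$. For every $L$ there is $K$ such that
\begin{enumerate}
\item every $L$-embedding $G\to H$ is $K$-close to a $K$-bi-Lipschitz homeomorphism;
\item if $n\ge2$, every $L$-bi-Lipschitz map from an $L$-Delone set of $G$ into $H$ extends to a $K$-bi-Lipschitz homeomorphism $G\to H$.
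\end{enumerate}
\end{theorem}

The main new ingredient of Theorem~\ref{t1.3} is a large scale extension theorem, valid in every dimension. A \emph{LIP embedding} is an injective locally bi-Lipschitz map, and a \emph{LIP homeomorphism} is a homeomorphism with this property. A map is \emph{$c$-small} if it is $c$-close to the identity. By $O_r(A)$ we denote the open $r$-neighborhood of a set $A$.

\begin{theorem}\label{t1.6}
Let $G$ be a simply connected solvable Lie group. For every $C$ there is $C'$ such that, for any set $A\subset G$, every $C$-small LIP embedding $O_{C'}(A)\to G$ coincides on $A$ with a $C'$-small LIP homeomorphism of $G$.
\end{theorem}

The closest earlier results are the following. Theorem~\ref{t1.3}(1) is due to Tukia and V\"ais\"al\"a \cite{TV1}, \cite{TV2} for real hyperbolic spaces, and Xie \cite{Xie} proved its analogue for universal covers of closed negatively curved manifolds of dimension $\ne4$. Both arguments use the homeomorphism induced on the boundary at infinity, which is not available here. Bounded rigidity \cite{CFY}, \cite{GTY} applies to far more general manifolds, and we use it, but the homeomorphism it gives has no uniform modulus of continuity. Surgery theory with bounded geometry is discussed in \cite{At}, \cite{BW}. Attie \cite{At} treats products of compact manifolds with Euclidean spaces, so Theorem~\ref{t1.3}(1) for $M=\IR^n$ may also be within reach of his methods.

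Our local tool is Sullivan's Lipschitz version \cite{Su} of the Edwards--Kirby deformation theorem \cite{EK}. The idea of gluing in finitely many rounds, and of getting a uniform constant from finitely many choices, comes from \cite{TV1}, \cite{TV2}. Rescaling one cyclic direction at a time is familiar from the work of Farrell and Hsiang \cite{FH}. A Euclidean form of the last step, Proposition~\ref{p5.2}, is in \cite{DK2}.

We do not decide which solvable, or even nilpotent, Lie groups are coarsely equivalent. Corollary~\ref{c1.4} only shows that this problem is the same as their bi-Lipschitz classification. We also leave Theorem~\ref{t1.3} open in dimensions below five.

\section{Locally bi-Lipschitz maps}\label{s2}

The space $\IR^k$ carries the sup-norm. For a partially defined map $u$ we put $\supp u=\{x:u(x)\ne x\}$. We use two theorems of Sullivan \cite{Su}; detailed proofs are in \cite[\S\S3--4]{TV1}.

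\begin{theorem}\label{t2.1}
Let $Q$ be a compact subset of an open set $U\subset\IR^k$, where $k$ is arbitrary. For every $\e>0$ there is $\delta>0$ such that every $\delta$-small LIP embedding $u:U\to\IR^k$ coincides on $Q$ with an $\e$-small LIP homeomorphism of $\IR^k$.
\end{theorem}

In the sources this is stated as a small deformation $u_t$ of $u$ through LIP embeddings, constant outside a compact set, with $u_1|Q=\id$. The required homeomorphism is $u\circ u_1^{-1}$ on $u(U)$ and the identity elsewhere.

\begin{theorem}\label{t2.2}
Every homeomorphism between Riemannian manifolds of dimension $\ne4$ is a uniform limit of LIP homeomorphisms.
\end{theorem}

We need a form of Theorem~\ref{t2.1} which is uniform in $Q$ and controls the support.

\begin{lemma}\label{l2.3}
For any bounded set $B\subset\IR^k$ and $\e\in(0,1)$ there is $\delta\in(0,\e)$ with the following property. If $A\subset B$ and $u:O_\e(A)\to\IR^k$ is a $\delta$-small LIP embedding, then there is an $\e$-small LIP homeomorphism $\Phi$ of $\IR^k$ with $\Phi|A=u|A$ and $\supp\Phi\subset O_\e(\supp u)$.
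\end{lemma}

\begin{proof}
We may assume that $S=\supp u$ is not empty. Extend $u$ by the identity over the set $W=\{x:d(x,S)>\e/4\}$. If $\delta<\e/4$, then $u(S)\cap W=\emptyset$, so the extension $\tilde u$ is a LIP embedding.

Let $V=O_{\e/2}(S)$, let $B'$ be the closed $2$-neighborhood of $B$, and put $A'=A\cup(B'\setminus V)$. The map $\tilde u$ is defined on $O_{\e/4}(A')$. Let $Q$ be the union of the closed cubes of a fixed grid of side $\e/16$ that meet $A'$, and let $U=O_{\e/16}(Q)\subset O_{\e/4}(A')$. Only finitely many pairs $(Q,U)$ can occur. So Theorem~\ref{t2.1} provides one $\delta$ for which $\tilde u|Q$ always extends to an $\frac\e4$-small LIP homeomorphism $\Phi_0$.

This homeomorphism is the identity on $B'\setminus V$. Since $V\subset O_{3/2}(B)$, both $\Phi_0(V)$ and $\Phi_0^{-1}(V)$ lie in $B'$, whence $\Phi_0(V)=V$. Let $\Phi$ be $\Phi_0$ on $B'$ and the identity elsewhere.
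\end{proof}

\section{Proof of Theorem~\ref{t1.6}}\label{s3}

We argue by induction on the dimension of the group, turning its coordinates one by one into Euclidean parameters. In $\IR^k\times G$ we measure the two factors separately. Points $(p,g)$ and $(p',g')$ are \emph{$(\e,C)$-close} if $\|p-p'\|\le\e$ and $d(g,g')\le C$. This defines $(\e,C)$-small maps and, with strict inequalities, the neighborhoods $O_{\e,C}(A)$. Theorem~\ref{t1.6} is the case $k=0$ of the next proposition.

\begin{proposition}\label{p3.1}
Let $G$ be a simply connected solvable Lie group, $B\subset\IR^k$ a bounded set, and $\e\in(0,1)$. There is $\delta\in(0,\e)$ such that for every $C>0$ there is $C'>0$ with the following property. If $A\subset B\times G$ and $u:O_{\e,C'}(A)\to\IR^k\times G$ is a $(\delta,C)$-small LIP embedding, then there is an $(\e,C')$-small LIP homeomorphism $\Phi$ of $\IR^k\times G$ with
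$$\Phi|A=u|A\quad\mbox{and}\quad\supp\Phi\subset O_{\e,C'}(\supp u).$$
\end{proposition}

It is essential that $\delta$ does not depend on $C$.

\begin{proof}
For the trivial group this is Lemma~\ref{l2.3}. Otherwise fix a non-zero $1$-Lipschitz homomorphism $s:G\to\IR$ and a one-parameter subgroup $a$ with $s(a(t))=t$. The kernel $G_1$ of $s$ is a simply connected solvable group of smaller dimension. We give it the induced Riemannian metric and assume that the proposition holds for $G_1$ and all $k$.

Put $B'=O_1(B)$. For $\eta\in(0,\frac18)$ let $\delta(\eta)<\eta$ be the number provided for the group $G_1$, the set $B'\times[-2,2]\subset\IR^{k+1}$, and $\eta$. Given $T>0$, we call $s(g)/T$ the \emph{height} of the point $(p,g)$.

\begin{claim}\label{cl3.2}
For any $\eta\in(0,\frac18)$ and $T,D>0$ there is $D'=D'(\eta,T,D)$ with the following property. Let $A'\subset B'\times G$ be a set whose heights lie in an interval $I$ of length $\le4$. Let $v$ be a $(\delta(\eta),D)$-small LIP embedding, defined at least on $O_{\eta,D'}(A')$, which changes heights by at most $\delta(\eta)$. Then there is a LIP homeomorphism $\Psi$ of $\IR^k\times G$ such that
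\begin{enumerate}
\item $\Psi|A'=v|A'$;
\item $\Psi$ is $(\eta,D')$-small and changes heights by at most $\eta$;
\item each $x\in\supp\Psi$ is $(\eta,D')$-close to some $y\in\supp v$, where the height of $y$ lies in $O_\eta(I)$ and differs from that of $x$ by less than $\eta$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\tau$ be the midpoint of $I$, and consider the diffeomorphism
$$\chi:\IR^{k}\times\IR\times G_1\to\IR^k\times G,\qquad\chi(p,\sigma,g)=\big(p,\;a(\tau T)\,g\,a(\sigma T)\big).$$
The point $\chi(p,\sigma,g)$ has height $\tau+\sigma$. For $|\sigma|\le3$ the distance from $g\,a(\sigma T)$ to $g$ is bounded in terms of $T$. Left translations are isometries, and the inclusion $G_1\to G$ is proper. Hence there is an increasing function $\theta$, depending on $T$ but not on $\tau$, such that for $|\sigma|,|\sigma'|\le3$ each of the numbers
$$d_{G_1}(g,g')\quad\mbox{and}\quad d_G\big(a(\tau T)\,g\,a(\sigma T),\;a(\tau T)\,g'a(\sigma'T)\big)$$
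is at most $\theta$ of the other.

Let $C''$ be the constant provided by the inductive hypothesis for $C=\theta(D)$, and put $D'=\theta(C'')+1$. The map $\chi^{-1}v\chi$ is defined and $(\delta(\eta),\theta(D))$-small on $O_{\eta,C''}(\chi^{-1}(A'))$. Apply the inductive hypothesis to its restriction to this set, and conjugate the resulting homeomorphism by $\chi$. The support lies in the region $|\sigma|\le2+2\eta<3$, where the comparison by $\theta$ is valid. This gives (1)--(3).
\end{proof}

Now we choose the constants. Put
$$\e_2=\e/8,\qquad\e_1=\delta(\e_2)/2,\qquad\delta=\delta(\e_1).$$
Given $C$, put
$$T=C/\delta,\quad D_1=D'(\e_1,T,C),\quad D_2=D'(\e_2,T,C+D_1),\quad C'=D_1+D_2+1.$$
Let $A$ and $u$ be as in the proposition. By the choice of $T$, the map $u$ changes heights by at most $\delta$. Let $A^+=O_{\e_2,D_2}(A)$.

For each $j\in\IZ$ apply Claim~\ref{cl3.2}, with $\eta=\e_1$ and $v=u$, to the part of $A^+$ with heights in $I_j=[4j-1,4j+1]$. The resulting homeomorphisms are supported over the disjoint intervals $O_{2\e_1}(I_j)$. So they combine into an $(\e_1,D_1)$-small LIP homeomorphism $\Phi_1$, which changes heights by at most $\e_1$.

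The LIP embedding $u_1=\Phi_1^{-1}\circ u|A^+$ is $(\delta(\e_2),C+D_1)$-small and changes heights by at most $\delta(\e_2)$, because $\delta+\e_1\le\delta(\e_2)$. It fixes all points of $A^+$ with heights in $\bigcup_jI_j$.

Apply Claim~\ref{cl3.2} again, with $\eta=\e_2$ and $v=u_1$, to the part of $A$ with heights in $J_j=[4j+\frac12,4j+\frac72]$. A point of $\supp u_1$ with height in $O_{\e_2}(J_j)$ has height in $(4j+1,4j+3)$. By (3), the $j$-th homeomorphism is therefore supported over $(4j+1-\e_2,4j+3+\e_2)\subset J_j$. These homeomorphisms combine into an $(\e_2,D_2)$-small LIP homeomorphism $\Phi_2$. It coincides with $u_1$ at the points of $A$ with heights in $\bigcup_jJ_j$. At the other points of $A$ both maps are the identity.

Thus $\Phi=\Phi_1\circ\Phi_2$ is $(\e,C')$-small and coincides with $u$ on $A$. Since $\supp u_1\subset\supp u\cup\supp\Phi_1$, condition (3) gives $\supp\Phi\subset O_{\e,C'}(\supp u)$.
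\end{proof}

\section{Gluing with finitely many choices}\label{s4}

A Riemannian manifold of bounded geometry is bi-Lipschitz homeomorphic to a simplicial complex of bounded degree, with the path metric in which all simplices are regular with unit edges \cite{At}, \cite{Bo}. In this section $X$ and $Y$ are such complexes, obtained from simply connected manifolds of the same dimension.

We call a map $X\to Y$ \emph{discrete} if it is constant on every open simplex and its values are vertices. Every $L$-embedding is $L'$-close to a discrete $L'$-embedding, where $L'$ depends only on $L$.

\begin{theorem}\label{t4.1}
Let $\F$ be a family of discrete $L$-embeddings $X\to Y$. Let $0<c_0\le\dots\le c_N$ and $r>L(2c_N+L)$. Let $\U_1\cup\dots\cup\U_N$ be a cover of the vertex set of $X$ by sets of vertices of diameter $\le D$, such that distinct members of each $\U_j$ are at distance $>4Nr$. Put $\hat U=O_{2Nr}(U)$, and assume the following.
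\begin{itemize}
\item[(E)] For any $f\in\F$, $U\in\U_j$ and $A\subset\hat U$, every LIP embedding $O_r(A)\to Y$ which is $c_{j-1}$-close to $f$ coincides on $A$ with a LIP homeomorphism $X\to Y$ which is $c_j$-close to $f$ on $\hat U$.
\end{itemize}
Then there is $K$ such that every $f\in\F$ is $c_N$-close to a $K$-bi-Lipschitz homeomorphism.
\end{theorem}

\begin{proof}
Put $\rho_j=(2N-2j+1)r$. By induction on $j$, simultaneously for all $f\in\F$, we construct open LIP embeddings $h_U:\hat U\to Y$, $U\in\U_j$, such that
\begin{enumerate}
\item $h_U$ is $c_j$-close to $f$;
\item $h_U=h_V$ on $O_{\rho_j}(U)\cap O_{\rho_j}(V)$ whenever $V\in\U_i$ and $i<j$;
\item every $h_U$ has the form $\beta\circ h\circ\alpha^{-1}$, where $h$ belongs to a finite set of \emph{models} independent of $f$, and $\alpha,\beta$ are simplicial isomorphisms between finite subcomplexes, isometric on the domain and on the image of $h$. Each model is the restriction of a LIP homeomorphism $X\to Y$ to a bounded open set.
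\end{enumerate}
Distinct members of one family $\U_j$ have disjoint neighborhoods $\hat U$, so they need no compatibility condition.

Suppose that the maps $h_V$ are constructed for all $V\in\mathcal V=\bigcup_{i<j}\U_i$. By (2), their restrictions to the sets $O_{\rho_{j-1}}(V)$ define a single map $F_{j-1}$. Fix $f\in\F$ and $U\in\U_j$, and put
$$A=O_{\rho_j}(U)\cap\bigcup_{V\in\mathcal V}O_{\rho_j}(V).$$
For $j=1$ this set is empty. The map $F_{j-1}$ is defined on $O_r(A)$, and we claim that it is injective there. If $F_{j-1}(x)=F_{j-1}(x')$, then $d(f(x),f(x'))\le2c_N$ and hence $d(x,x')<r$. Since $x\in O_{\rho_j+r}(V)$ for some $V\in\mathcal V$, both points lie in $O_{\rho_{j-1}}(V)$, where $F_{j-1}=h_V$ is injective. So (E) provides a map satisfying (1) and (2).

To obtain (3), we use the same solution whenever the same problem occurs. Choose a vertex $x_U\in U$, and put $R_1=2D+6Nr$ and $R=LR_1+L+c_N+1$. The \emph{pattern} of $(f,U)$ consists of
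\begin{itemize}
\item the subcomplexes $P\subset X$ and $Q\subset Y$ formed by the simplices that meet the $3R$-balls around $x_U$ and $f(x_U)$, with these base points;
\item the set $U$ and the restriction of $f$ to $O_{R_1}(x_U)$;
\item the sets $V\in\mathcal V$ with $\hat V\cap\hat U\ne\emptyset$, together with the maps $h_V$.
\end{itemize}
All these maps have domains in $O_{R_1}(x_U)$ and images in $O_R(f(x_U))$. An isomorphism of patterns is a pair of simplicial isomorphisms $\alpha,\beta$ which carries the data of one pattern to those of the other. A geodesic between two points of an $R$-ball stays in the concentric $2R$-ball. So $\alpha$ and $\beta$ restrict to isometries between the $R$-balls around the base points.

There are only finitely many isomorphism classes of patterns. Indeed, $P$ and $Q$ have bounded size, and $f$ is discrete. By (3), each $h_V$ is determined by one of finitely many models and by simplicial embeddings into $P$ and $Q$ of the smallest subcomplexes containing the domain and the image of that model.

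In each class choose one representative $(f_0,U_0)$ and one solution of (E) for it. Let $h$ be the restriction of this solution to $\hat U_0$. For every $(f,U)$ in the class, choose an isomorphism $(\alpha,\beta)$ from the representative and put $h_U=\beta\circ h\circ\alpha^{-1}$. Conditions (1) and (2) involve only the pattern and distances inside the $R$-balls, so they are preserved. This completes the induction.

The sets $O_{\rho_N}(U)=O_r(U)$ cover $X$. So we obtain a local homeomorphism $F:X\to Y$ which is $c_N$-close to $f$. Each model extends to a LIP homeomorphism and has a relatively compact domain, and there are finitely many models. Hence $F$ is locally $K$-bi-Lipschitz, with $K$ independent of $f$.

Being close to an $L$-embedding, $F$ is proper. So it is a covering, and it is a homeomorphism because $Y$ is simply connected. The maps $F$ and $F^{-1}$ are locally $K$-Lipschitz on geodesic spaces, and therefore $K$-Lipschitz.
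\end{proof}

\section{Moving Delone sets}\label{s5}

In this section $G$ is a connected Lie group of dimension $\ge2$. A set is \emph{$s$-separated} if its points are at mutual distance $\ge s$.

\begin{lemma}\label{l5.1}
For any $s,D>0$ there is $K$ with the following property. Let $S\subset G$ be $s$-separated, and let $p,q$ be points with $d(p,q)\le D$, both at distance $\ge s$ from $S$. Then some $K$-bi-Lipschitz diffeomorphism of $G$, compactly supported in $O_{D+1}(p)$, sends $p$ to $q$ and fixes $S$ pointwise.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of configurations $(p_k,q_k,S_k)$ whose best constants tend to infinity. By left-invariance we may assume that $p_k=e$, and we may discard the points of $S_k$ outside $O_{D+2}(e)$. After passing to a subsequence, $q_k\to q$ and $S_k$ converges to a finite set $S$ which contains neither $e$ nor $q$.

The manifold $O_{D+1}(e)\setminus S$ is connected. So it has a compactly supported diffeomorphism $\psi$ with $\psi(e)=q$. For large $k$ the support of $\psi$ misses $S_k$. Compose $\psi$ with diffeomorphisms which send $q$ to $q_k$, are supported in a fixed small ball around $q$, and tend to the identity in the $C^1$-topology. The compositions have bounded constants, a contradiction.
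\end{proof}

\begin{proposition}\label{p5.2}
For any $s,D>0$ there is $K$ such that every $D$-small bijection $\varphi:A\to A'$ between $s$-separated subsets of $G$ extends to a $K$-bi-Lipschitz homeomorphism of $G$.
\end{proposition}

\begin{proof}
For each $a\in A$ choose a point $a^*$ with $d(a,a^*)\le s/4$ and $d(a^*,A')\ge s/8$. We can take $a^*=a$ if $d(a,A')\ge s/8$, and any point at distance $s/4$ from $a$ otherwise.

We move each $a$ first to $a^*$ and then to $\varphi(a)$. The second series of moves starts only when the first is complete. Then, in whatever order the points are moved within a series, the current configuration is always $\frac s8$-separated.

Color $A$ so that points of one color are at distance $>4(D+s+1)$. The number of colors needed depends only on $G,s,D$. In each series move the points one color at a time, using Lemma~\ref{l5.1} with the constants $s/8$ and $D+s$, and keeping all other current points fixed. The diffeomorphisms used for one color have disjoint supports. So they combine into a single diffeomorphism with the same bi-Lipschitz constant. The required map is the composition of boundedly many such diffeomorphisms.
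\end{proof}

\section{Proof of Theorem~\ref{t1.3}}\label{s6}

A continuous coarse equivalence is a \emph{bounded homotopy equivalence} if it has a continuous coarse inverse such that both compositions are homotopic to the identity by homotopies with uniformly bounded tracks. By the usual induction over skeleta, every coarse equivalence between uniformly contractible manifolds of bounded geometry is close to a bounded homotopy equivalence. In particular, two such manifolds are properly homotopy equivalent, so they have the same dimension.

We use the bounded rigidity theorem of Chang, Ferry and Yu \cite{CFY}, which was generalized by Guentner, Tessera and Yu \cite{GTY}.

\begin{theorem}\label{t6.1}
Let $M$ be a uniformly contractible manifold of bounded geometry, of finite asymptotic dimension, and of dimension $\ge5$. Then every bounded homotopy equivalence between $M$ and a complete Riemannian manifold of the same dimension is boundedly homotopic to a homeomorphism.
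\end{theorem}

A simply connected solvable Lie group has finite asymptotic dimension \cite{CG}. This means that there is $N$ such that, for every $\rho$, the group is covered by $N$ families of uniformly bounded sets, the members of each family being at mutual distance $>\rho$.

\begin{proposition}\label{p6.2}
Let $G$ be a simply connected solvable Lie group of any dimension, and let $M'$ be a Riemannian manifold of bounded geometry. If a coarse equivalence $f:G\to M'$ is close to a LIP homeomorphism, then it is close to a bi-Lipschitz homeomorphism.
\end{proposition}

\begin{proof}
Replace $G$ and $M'$ by complexes $X$ and $Y$ as in Section~\ref{s4}. Theorem~\ref{t1.6} remains valid for $X$. We may assume that $f$ is a discrete $L$-embedding which is $b$-close to a LIP homeomorphism $h_0$.

Given $c>0$, let $C'(c)$ be the constant of Theorem~\ref{t1.6} for $C=L(b+c+L)$. Suppose that a LIP embedding $h:O_{C'(c)}(A)\to Y$ is $c$-close to $f$. For $u=h_0^{-1}\circ h$ we have $d(f(u(x)),f(x))\le b+c$, so $u$ is $C$-small. Hence $u$ coincides on $A$ with a $C'(c)$-small LIP homeomorphism $\Phi$ of $X$. The LIP homeomorphism $h_0\circ\Phi$ coincides with $h$ on $A$, and it is $(b+LC'(c)+L)$-close to $f$.

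Let $N$ be given by the finite asymptotic dimension of $X$. Put $c_0=1$ and
$$c_j=c_{j-1}+b+LC'(c_{j-1})+L\quad\mbox{for }1\le j\le N.$$
Take $r$ greater than $L(2c_N+L)$ and than all the numbers $C'(c_j)$. Finally, choose a cover of the vertex set by $N$ uniformly bounded families with separation $>4Nr$. Condition (E) holds for $\F=\{f\}$, so Theorem~\ref{t4.1} applies.
\end{proof}

Now let $M$ and $M'$ be as in Theorem~\ref{t1.3}. The identity component of the isometry group of $M$ is a connected Lie group, coarsely equivalent to $M$. Every connected Lie group is coarsely equivalent to a simply connected solvable one \cite[Lemma~6.7]{Co}. So there is a coarse equivalence $G\to M$ with $G$ simply connected and solvable, and then $\dim G=\dim M\ge5$.

By Theorems~\ref{t6.1} and \ref{t2.2} and Proposition~\ref{p6.2}, every coarse equivalence from $G$ to a uniformly contractible manifold of bounded geometry is close to a bi-Lipschitz homeomorphism. In particular, there is a bi-Lipschitz homeomorphism $\iota:G\to M$. If $f:M\to M'$ is a coarse equivalence, then $f\circ\iota$ is close to a bi-Lipschitz homeomorphism $F$, and $f$ is close to $F\circ\iota^{-1}$. This proves (1).

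For (2), let $\varphi$ be a coarse isomorphism between Delone sets $A\subset M$ and $A'\subset M'$. Composing $\varphi$ with a nearest point map $M\to A$, we obtain a coarse equivalence $M\to M'$ which extends $\varphi$. By the preceding paragraph, there is a bi-Lipschitz homeomorphism $F:G\to M'$ which is close to $\varphi\circ\iota$ on $\iota^{-1}(A)$. Then $F^{-1}\circ\varphi\circ\iota$ is a $D$-small bijection between $s$-separated subsets of $G$, for some $s,D>0$. By Proposition~\ref{p5.2} it extends to a bi-Lipschitz homeomorphism $\Psi$ of $G$. The map $F\circ\Psi\circ\iota^{-1}$ extends $\varphi$.

\section{Rescaling nilpotent groups}\label{s7}

For nilpotent groups we replace Theorem~\ref{t6.1} by a passage to asymptotic cones. Let $G$ and $H$ be simply connected nilpotent Lie groups of dimension $n$. We regard them as complexes $X$ and $Y$ as in Section~\ref{s4}.

Write the Lie algebra of $G$ as $\IR^n=\bigoplus_iV_i$, where $\bigoplus_{i\ge j}V_i$ is the $j$-th term of the lower central series. Let $\delta_t$ act on $V_i$ by $t^i$, and put $|w|=\max_i\|w_i\|^{1/i}$. For $x\in G$ and $t\ge1$ define a chart and a group law on $\IR^n$ by
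$$c_{x,t}(u)=x\exp(\delta_tu),\qquad\exp\big(\delta_t(u*_tv)\big)=\exp(\delta_tu)\exp(\delta_tv).$$
As $t\to\infty$, the laws $*_t$ converge locally uniformly to the law of the associated Carnot group $G_\infty$. By the estimates of Guivarc'h \cite{Gu}, there is a constant $\kappa$ such that
\begin{equation}\label{e1}
\kappa^{-1}|(-u)*_tv|-\kappa/t\le t^{-1}d\big(c_{x,t}(u),c_{x,t}(v)\big)\le\kappa|(-u)*_tv|+\kappa/t,
\end{equation}
and balls of radius $t\ge1$ have volume comparable to a fixed power of $t$. Consequently, if $t_k\to\infty$ and the sequence $(u_k)$ is bounded, then for any points $x_k$
\begin{equation}\label{e2}
t_k^{-1}d\big(c_{x_k,t_k}(u_k),c_{x_k,t_k}(v_k)\big)\to0\quad\Longleftrightarrow\quad\|u_k-v_k\|\to0.
\end{equation}
We use the same notation for $H$.

\begin{lemma}\label{l7.1}
Let $f_k:X\to Y$ be $L$-embeddings, $x_k\in X$ and $t_k\to\infty$. Then a subsequence of the maps
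$$\hat f_k=c_{f_k(x_k),t_k}^{-1}\circ f_k\circ c_{x_k,t_k}$$
converges locally uniformly to a homeomorphism $g$ of $\IR^n$. Moreover, $g$ is a locally uniform limit of LIP homeomorphisms of $\IR^n$.
\end{lemma}

\begin{proof}
We have $\hat f_k(0)=0$. By (\ref{e1}) and (\ref{e2}), the maps $\hat f_k$ are locally uniformly bounded and asymptotically equicontinuous. So a subsequence converges locally uniformly to a continuous map $g$. By (\ref{e1}), $g$ is a bi-Lipschitz embedding $G_\infty\to H_\infty$ for the Carnot--Carath\'eodory metrics. It is proper and, by invariance of domain, open. Hence it is a homeomorphism.

For $n\ne4$ the last assertion follows from Theorem~\ref{t2.2}. Let $n=4$. By Pansu's theorem \cite{Pa}, $g$ has a differential almost everywhere, and this differential is a graded isomorphism. If the groups are abelian, then $g$ itself is a LIP homeomorphism.

Otherwise their Lie algebra is either the sum of the Heisenberg algebra and $\IR$, or the Engel algebra. In both cases $V_1$ contains a line $\ell$ which is respected by graded isomorphisms. It is the central line of $V_1$ in the first case, and the centralizer of $V_2$ in $V_1$ in the second. Choose Malcev coordinates $\IR^3\times\IR$ on $G_\infty$ and $H_\infty$ in which the left cosets of $\exp\ell$ are the vertical lines.

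By Fubini's theorem, almost every vertical line is mapped to a locally Lipschitz curve whose velocity is almost everywhere vertical. Such a curve lies in a vertical line, and by continuity the same holds for the image of every vertical line. This applies to $g^{-1}$ as well. Therefore
$$g(u,s)=(g'(u),\varphi(u,s)),$$
where $g'$ is a homeomorphism of $\IR^3$ and each $\varphi(u,\cdot)$ is a homeomorphism of $\IR$. After a reflection we may assume that all of the latter are increasing.

By Theorem~\ref{t2.2}, $g'$ is a limit of LIP homeomorphisms $g'_m$. Let $\varphi_m$ be the mollification of $\varphi$ at scale $1/m$, plus $s/m$. Then $\varphi_m$ is smooth and $\partial_s\varphi_m\ge1/m$. So the maps $(u,s)\mapsto(g'_m(u),\varphi_m(u,s))$ are LIP homeomorphisms, and they converge to $g$ locally uniformly.
\end{proof}

\begin{proposition}\label{p7.2}
For any $L$ and $\e>0$ there are $\eta\in(0,\e)$ and $t_0$ with the following property. Let $t\ge t_0$, let $f:X\to Y$ be an $L$-embedding, and let $x\in X$ and $A\subset O_{4t}(x)$. Then every LIP embedding $h:O_{\e t}(A)\to Y$ which is $\eta t$-close to $f$ coincides on $A$ with a LIP homeomorphism $X\to Y$ which is $\e t$-close to $f$ on $O_{4t}(x)$.
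\end{proposition}

\begin{proof}
Otherwise there are counterexamples $(t_k,f_k,x_k,A_k,h_k)$ with $t_k\to\infty$ and $\eta_k\to0$. We write them in the charts of Lemma~\ref{l7.1}, marking this by hats, and assume that $\hat f_k\to g$.

By (\ref{e1}), the balls $O_{4t_k}(x_k)$ correspond to subsets of one bounded set $B\subset\IR^n$. By (\ref{e2}), there is $\theta\in(0,1)$ such that $\hat h_k$ is defined on the Euclidean neighborhood $O_\theta(\hat A_k)$ for all large $k$. Also by (\ref{e2}), the supremum of $\|\hat h_k-g\|$ on this neighborhood tends to zero.

Fix an integer $m>1/\theta$, and let $\delta$ be given by Lemma~\ref{l2.3} for $B$ and $1/m$. Inversion is continuous in the homeomorphism group of $\IR^n$. So Lemma~\ref{l7.1} provides a LIP homeomorphism $g_m$ with
$$\|g_m-g\|\le1/m\quad\mbox{and}\quad\|g_m^{-1}\circ g-\id\|\le\delta/2\quad\mbox{on }O_1(B).$$
For all large $k$ the embedding $g_m^{-1}\circ\hat h_k$ is $\delta$-small on $O_{1/m}(\hat A_k)$. By Lemma~\ref{l2.3}, it coincides on $\hat A_k$ with a $\frac1m$-small LIP homeomorphism $\Phi$. Then $g_m\circ\Phi$ coincides with $\hat h_k$ on $\hat A_k$. On $B$ it differs from $g$ by at most $1/m+\omega(1/m)$, where $\omega$ is the modulus of continuity of $g$ on $O_1(B)$.

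Letting $m$ tend to infinity slowly with $k$, we get LIP homeomorphisms which extend $\hat h_k|\hat A_k$ and converge to $g$ uniformly on $B$. By (\ref{e2}), the corresponding homeomorphisms $X\to Y$ are $o(t_k)$-close to $f_k$ on $O_{4t_k}(x_k)$. This contradicts the choice of the counterexamples.
\end{proof}

\section{Proof of Theorem~\ref{t1.5}}\label{s8}

For (1) it suffices to apply Theorem~\ref{t4.1} to the family $\F$ of all discrete $L$-embeddings $X\to Y$.

For large $t$ take a maximal $t$-separated set $Z$ of vertices of $X$. For $z\in Z$ let $U_z$ be the set of vertices at distance $\le t$ from $z$. These sets cover the vertex set. By the volume estimate, $Z$ can be colored with $N$ colors, where $N$ does not depend on $t$, so that points of one color are at distance $>10t$. This splits the cover into families $\U_1,\dots,\U_N$.

Put $\e_N=1/(8LN)$, and let $\e_{j-1}$ be the number $\eta$ given by Proposition~\ref{p7.2} for $\e=\e_j$. Fix $t>2NL^2$ which exceeds all the corresponding thresholds $t_0$, and put $c_j=\e_jt$ and $r=t/N$. Then
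\begin{itemize}
\item $r>L(2c_N+L)$;
\item distinct members of $\U_j$ are at distance $>8t>4Nr$;
\item $\hat U_z\subset O_{4t}(z)$ and $\e_jt\le r$.
\end{itemize}
So Proposition~\ref{p7.2} yields condition (E), and Theorem~\ref{t4.1} proves (1).

For (2), let $A\subset G$ be an $L$-Delone set and let $\varphi:A\to H$ be $L$-bi-Lipschitz. Composing $\varphi$ with a nearest point map $G\to A$, we obtain an $L'$-embedding, where $L'$ depends only on $L$. Let $F$ be the homeomorphism given for it by (1). Then $F^{-1}\circ\varphi$ is a $D$-small bijection between $s$-separated subsets of $G$, where $s$ and $D$ depend only on $G,H,L$. Proposition~\ref{p5.2} extends it to a homeomorphism $\Psi$ of $G$, and $F\circ\Psi$ extends $\varphi$. Its bi-Lipschitz constant depends only on $G,H,L$.

\section{Proof of Theorems~\ref{t1.1} and \ref{t1.2}}\label{s9}

Theorem~\ref{t1.2} is the case $G=H=\IR^n$ of Theorem~\ref{t1.5}(2).

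Lattices in solvable Lie groups are cocompact. So in Theorem~\ref{t1.1} the groups $\Gamma$ and $\Lambda$ are Delone sets, and their word metrics are bi-Lipschitz equivalent to the induced metrics. Hence a bijection $\Gamma\to\Lambda$ which extends to a bi-Lipschitz homeomorphism is a coarse isomorphism.

Conversely, let $\varphi:\Gamma\to\Lambda$ be a coarse isomorphism. It is bi-Lipschitz for the word metrics. The groups $G$ and $H$ are coarsely equivalent, so they have the same dimension. Now $\varphi$ extends by Theorem~\ref{t1.3}(2) if $\dim G\ge5$, and by Theorem~\ref{t1.5}(2) if the groups are nilpotent.

\end{document}
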